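\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}

\title[Riesz transforms, degree and step]{The growth of Riesz transforms with the degree of a potential and the step of a group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H=-\Delta+V$ on $\R^n$, where $V$ is an arbitrary nonnegative polynomial of degree at most $d$. We show that for $2<p<\infty$
\[
\|V^{1/2}H^{-1/2}\|_{p\to p}\le Cd^{1-2/p},\qquad \|\nabla H^{-1/2}\|_{p\to p}\le C_{p,\ve}\,d^{1-2/p+\ve},
\]
with constants independent of the dimension, and that the exponent $1-2/p$ is optimal. We also show that the horizontal Riesz transform of a stratified group of step $s$ can have norm at least $cs^{1-2/p}$. Hence for $p>2$ no bound is valid on all stratified groups. For groups of Grushin type and $2<p<4$ this exponent is exact.
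\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A remarkable feature of the Riesz transform $\nabla(-\Delta)^{-1/2}$ in $\R^n$ is that its norm on $L^p$, $1<p<\infty$, is bounded by a constant that depends on $p$ alone. This theorem of Stein \cite{S1} raises the question of which other operators have Riesz transforms with bounds of the same uniformity.

A natural class to consider is that of the sub-Laplacians on stratified groups. Let $\G$ be such a group, let $Z_1,\dots,Z_k$ be a basis of its first layer, and set $L=\sum Z_i^2$ and $\Gamma(f)=\sum|Z_if|^2$. Denote by $\mathcal R_p(\G)$ the best constant in
\begin{equation}\label{RG}
\|\sqrt{\Gamma(f)}\|_p\le \mathcal R_p(\G)\,\|(-L)^{1/2}f\|_p,\qquad f\in C_0^\infty(\G).
\end{equation}
Integration by parts gives $\mathcal R_2(\G)=1$, and $\mathcal R_p(\G)$ is finite for $1<p<\infty$, see \cite{LV}, \cite{A}. Coulhon, M\"uller and Zienkiewicz \cite{CMZ} bounded it independently of the dimension on the Heisenberg groups, and their result was extended to groups of Heisenberg type in \cite{LP}, \cite{Bar}. One is led to ask whether $\mathcal R_p(\G)$ is bounded independently of $\G$ and, if it is not, how fast it can grow.

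Sub-Laplacians are tied, through their representations, to Schr\"odinger operators $H=-\Delta+V$ with polynomial potentials. For these the problem lies in the range $p>2$. Indeed, for $p\le2$ the operators $\nabla H^{-1/2}$ and $V^{1/2}H^{-1/2}$ are bounded for every locally integrable $V\ge0$, see \cite{Si}, \cite{AB}, whereas for $p>2$ singular potentials give counterexamples, see \cite{Sh}, \cite{KW}. The theory of Shen \cite{Sh} covers all nonnegative polynomials, but it goes through reverse H\"older and doubling constants, which depend on both the dimension and the degree. Dimension-free bounds were obtained for the harmonic oscillator in \cite{HRST}, and by Urban and Zienkiewicz \cite{UZ} for polynomials satisfying an additional condition of C.~Fefferman.

The aim of this paper is to prove dimension-free bounds for all nonnegative polynomials, to find the exact exponent of their growth with the degree, and to answer the question on groups. Throughout, a constant depends only on the parameters displayed as its subscripts.

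\begin{theorem}\label{T:upper}
Let $n,d\ge1$, let $V\ge0$ be a polynomial on $\R^n$ of degree at most $d$, and let $H=-\Delta+V$. For every $\ve>0$ one has
\begin{align}
\|V^{1/2}H^{-1/2}\|_{p\to p}&\le C\,d^{1-2/p}, && 2\le p\le\infty,\label{U1}\\
\|\nabla H^{-1/2}\|_{p\to p}&\le C_{p,\ve}\,d^{1-2/p+\ve}, && 2\le p<\infty,\label{U2}\\
\|VH^{-1}\|_{p\to p}&\le C_\ve\,d^{2-2/p+\ve}, && 1\le p\le\infty.\label{U3}
\end{align}
\end{theorem}

None of these exponents can be lowered.

\begin{theorem}\label{T:lower}
There exist $c,d_0>0$ with the following property. For every $n\ge3$ and $d\ge d_0$ there is a polynomial $V=P^2$ on $\R^n$, of degree at most $d$, for which the norms in \eqref{U1} and \eqref{U2} are at least $c\,d^{1-2/p}$, and the norm in \eqref{U3} is at least $c\,d^{2-2/p}$.
\end{theorem}

To state the result on groups, we say that $\G$ is of \emph{Grushin type} if the chosen basis can be split as $X_1,\dots,X_n,Y_1,\dots,Y_m$, where the $X_i$ commute with each other and the ideal generated by the $Y_j$ is abelian. The Heisenberg groups, the Engel group and the model filiform groups, with their standard bases, are examples.

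\begin{theorem}\label{T:groups}
\emph{(i)} For every sufficiently large $s$ there is a stratified group $\G_s$ of Grushin type, of step $s$ and with four generators, such that
\[
\mathcal R_p(\G_s)\ge c\,s^{1-2/p},\qquad 2<p<\infty.
\]
\emph{(ii)} If $\G$ is of Grushin type and has step at most $s$, then for every $\ve>0$
\[
\mathcal R_p(\G)\le C_{p,\ve}\,s^{1-2/p+\ve},\qquad 2<p<4.
\]
\end{theorem}

\begin{corollary}
There is no $p>2$ for which \eqref{RG} holds with one constant on all stratified groups. For $2<p<4$, the supremum of $\mathcal R_p(\G)$ over the groups of Grushin type of step at most $s$ is $s^{1-2/p+o(1)}$ as $s\to\infty$.
\end{corollary}

We do not know whether the bound in (ii) holds for $p\ge4$, or for general stratified groups. Nor do we know whether $\ve$ can be removed from \eqref{U2}, \eqref{U3} and (ii).

All the upper bounds come from one pointwise estimate for $e^{-tH}1$, Theorem \ref{T:decay} below. Its proof has three ingredients:
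\begin{itemize}
\item[1)] a Remez type inequality: a polynomial of degree $d$ on the line is below half of its value at the origin only on a set of logarithmic measure at most $2\log d+C$;
\item[2)] a Faber--Krahn type inequality: a Gaussian function that vanishes on a set of measure $\theta$ has Rayleigh quotient at least $2\theta$;
\item[3)] the fact that Brownian motion in logarithmic time is a stationary Ornstein--Uhlenbeck process.
\end{itemize}
Applied along a random Gaussian line, 1) shows that $V$ stays large at most scales around a point where it is large. By 2) and 3), Brownian motion is killed at a definite rate at each of those scales. The constants $2$ in 1) and 2) are both sharp, and it is because they match that we obtain the optimal exponents.

We end by indicating the earlier ideas on which we rely. The study of $V^aH^{-a}1$ through the Feynman--Kac formula is due to Kucharski and Wr\'obel \cite{KW}. The passage from second order to first order estimates by imaginary powers is taken from Auscher and Ben Ali \cite{AB}. Summing Gaussian eigenvalues over scales is familiar from the monotonicity formulas of free boundary theory, see \cite[Chapter 12]{CS}, and bounds for the logarithmic measure of sublevel sets of polynomials appear in \cite{P}. Our examples are polynomial versions of the ``crushed ice'' of \cite{RT}. For recent progress on Riesz transforms of general complete manifolds we refer to \cite{CJLL} and \cite{CDLY}.

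\section{Background}

\subsection{Assumptions}\label{SS:ass}

Functions are complex valued, and $|\nabla f|$ is the Euclidean length of the gradient. In what follows $V\ge0$ is a polynomial on $\R^n$ of degree at most $d$. The operator $H=-\Delta+V$ is essentially self-adjoint on $C_0^\infty(\R^n)$, and its closure is injective. Its semigroup is given by
\begin{equation}\label{FK}
e^{-tH}f(x)=\E\Big[f(x+\sqrt2\,W_t)\exp\Big(-\int_0^tV(x+\sqrt2\,W_\sigma)\,d\sigma\Big)\Big],
\end{equation}
where $W$ is a standard Brownian motion. The identity $\|\nabla f\|_2^2+\|V^{1/2}f\|_2^2=\|H^{1/2}f\|_2^2$ shows that $\nabla H^{-1/2}$ and $V^{1/2}H^{-1/2}$ are contractions on $L^2$.

Let $\G$ be of Grushin type and of step at most $s$, and let $\mathfrak n$ be the ideal generated by the $Y_j$. We use the coordinates
\[
\R^n\times\mathfrak n\ni(x,y)\longmapsto\exp(y)\exp(x\cdot X).
\]
In these coordinates the Haar measure is Lebesgue measure, and the left-invariant fields are
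\begin{equation}\label{fields}
X_i=\p_{x_i},\qquad Y_j=b_j(x)\cdot\nabla_y,\qquad b_j(x)=e^{\operatorname{ad}(x\cdot X)}Y_j.
\end{equation}
Each $b_j$ is a polynomial of degree at most $s-1$. The operator $L$ is essentially self-adjoint on $C_0^\infty(\G)$, and its closure is injective.

We denote by $\gamma$ the standard Gaussian measure on $\R^n$, and by $\varphi$ and $\Phi$ the standard normal density and distribution function.

\subsection{Some known results}

The first result that we need is Bernstein's inequality on several intervals, due to Baran \cite{Ba} and Totik \cite{T}, together with the classical formula for their equilibrium measure, for which see also \cite{T}.

\begin{theorem}\label{T:bern}
Let $K\subset\R$ be a finite union of disjoint nondegenerate compact intervals $[a_j,b_j]$, and let $\omega$ be the density of its equilibrium measure. If $Q$ is a real polynomial of degree at most $d$, then
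\[
|Q'(t)|\le\pi d\,\omega(t)\max_K|Q|
\]
in the interior of $K$. Moreover, there are points $\xi_j$, one in each bounded component of $\R\setminus K$, such that for $z\notin K$
\[
\Big|\int_K\frac{\omega(t)\,dt}{z-t}\Big|^2=\frac{\prod_j|z-\xi_j|^2}{\prod_j|z-a_j||z-b_j|}.
\]
\end{theorem}

Let $\lambda(b)$ be the first Dirichlet eigenvalue of $-f''+xf'$ in $L^2((b,\infty),\varphi\,dx)$. Gaussian rearrangement gives the following inequality, see \cite{E}, \cite{CK}.

\begin{theorem}\label{T:ehr}
If $0\le g\in W^{1,2}(\gamma)$ and $\gamma(\{g=0\})\ge\Phi(b)$, then
\[
\int|\nabla g|^2d\gamma\ge\lambda(b)\int g^2d\gamma.
\]
\end{theorem}

We call an operator $A$ \emph{admissible} if it is nonnegative, self-adjoint and injective on some $L^2$ space, and $e^{-tA}$ is a contraction on every $L^p$. For such operators Cowling \cite{C} proved that
\begin{equation}\label{imag}
\|A^{i\tau}\|_{r\to r}\le C_re^{\pi|\tau|},\qquad \tau\in\R,\quad 1<r<\infty.
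\end{equation}
We record a standard consequence.

\begin{lemma}\label{L:interp}
Let $A$ and $H$ be admissible, with $\mathrm{Dom}(H)\subset\mathrm{Dom}(A)$. Let $1<q,r<\infty$, and suppose that $AH^{-1}$ is bounded on $L^2$ and has norm at most $M$ on $L^q$. If $\frac2p=\frac1q+\frac1r$, then
\[
\|A^{1/2}H^{-1/2}\|_{p\to p}\le C_{q,r}M^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $f$ and $g$ have compact spectral support in $(0,\infty)$ for $H$ and $A$ respectively. The function $z\mapsto\langle H^{-z}f,A^{\bar z}g\rangle$ is entire and bounded on the strip $0\le\operatorname{Re}z\le1$. By the three lines theorem and density, $T_z=A^zH^{-z}$ is a uniformly bounded family on $L^2$, weakly continuous on the strip and analytic inside it. We have $T_{i\tau}=A^{i\tau}H^{-i\tau}$ and $T_{1+i\tau}=A^{i\tau}T_1H^{-i\tau}$. We estimate the first on $L^r$ and the second on $L^q$ by \eqref{imag}, and apply Stein's interpolation theorem \cite{S2}.
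\end{proof}

Next, let $A$ be admissible and $f\in\mathrm{Dom}(A)$. From
\[
A^{1/2}f=\frac1{2\sqrt\pi}\int_0^\infty(f-e^{-tA}f)\,t^{-3/2}dt
\]
and $\|f-e^{-tA}f\|_p\le\min(2\|f\|_p,t\|Af\|_p)$ one obtains
\begin{equation}\label{moment}
\|A^{1/2}f\|_p\le C\|f\|_p^{1/2}\|Af\|_p^{1/2},\qquad 1\le p\le\infty.
\end{equation}
Finally, Stein's theorem \cite{S1} states that in every dimension
\begin{equation}\label{stein}
\|\nabla f\|_p\le C_p\|(-\Delta)^{1/2}f\|_p,\qquad 1<p<\infty.
\end{equation}

\section{Upper bounds}

Our goal in this section is to prove Theorem \ref{T:upper} and part (ii) of Theorem \ref{T:groups}. Both rest on the following estimate.

\begin{theorem}\label{T:decay}
Let $t>0$ and $V(x)>0$.

\emph{(a)} For every $0<\beta<1$ one has
\[
e^{-tH}1(x)\le C_\beta\Big(\frac{d^2}{tV(x)}\Big)^\beta.
\]

\emph{(b)} For every $\ve>0$ there is $\beta=\beta(\ve)>1$ such that
\[
e^{-tH}1(x)\le C_\ve\frac{d^{2+\ve}}{(tV(x))^\beta}.
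\]
\end{theorem}

\subsection{The case of Schr\"odinger operators}

\subsubsection{Remez type estimates}

We begin with polynomials of one variable.

\begin{proposition}\label{P:remez}
Let $Q$ be a real polynomial of degree at most $d$ with $Q(0)=1$, and let $E=\{t\in\R:|Q(t)|\le\frac12\}$. Then
\[
\int_E\frac{dt}{|t|}\le2\log(18d).
\]
\end{proposition}

\begin{proof}
We may assume that $E\ne\emptyset$, so that $Q$ is not constant. Let $\rho>0$ be the distance from $0$ to $E$, and let $M=\max_{[-\rho,\rho]}|Q|\ge1$. Let $K$ be the set $\{|Q|\le M\}$ with its isolated points removed. It is a finite union of compact intervals and contains $E\cup[-\rho,\rho]$.

On $[-\rho,\rho]$ the function $|Q|$ takes the values $M$ and $\frac12$. By Theorem \ref{T:bern},
\[
\frac M2\le\int_{-\rho}^\rho|Q'|\,dt\le\pi dM\int_{-\rho}^\rho\omega\,dt.
\]
Set $F=\rho\,\big|\int_K(i\rho-t)^{-1}\omega(t)\,dt\big|$. Taking the imaginary part of the integral, we find
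\begin{equation}\label{Flow}
F\ge\int_K\frac{\rho^2}{t^2+\rho^2}\,\omega(t)\,dt\ge\frac12\int_{-\rho}^\rho\omega\,dt\ge\frac1{4\pi d}.
\end{equation}

We now bound $F$ from above. Number the components $[a_j,b_j]$ of $K$ from left to right so that $a_0<0<b_0$, and put $w(t)=|t-i\rho|$, which increases with $|t|$. For $j\ge1$, the point $\xi$ in the gap to the left of $[a_j,b_j]$ satisfies $w(\xi)\le w(a_j)$. For $j\le-1$, the point $\xi$ in the gap to the right of $[a_j,b_j]$ satisfies $w(\xi)\le w(b_j)$. Since $w(0)=\rho$ and $(\log w)'=t/(t^2+\rho^2)$, Theorem \ref{T:bern} gives
\[
F^2\le\frac{w(0)^2}{w(a_0)w(b_0)}\prod_{j\ge1}\frac{w(a_j)}{w(b_j)}\prod_{j\le-1}\frac{w(b_j)}{w(a_j)}
=\exp\Big(-\int_K\frac{|t|\,dt}{t^2+\rho^2}\Big).
\]
As $E\subset K\cap\{|t|\ge\rho\}$, we have
\[
\int_K\frac{|t|\,dt}{t^2+\rho^2}\ge\int_E\frac{dt}{|t|}-\int_{|t|\ge\rho}\frac{\rho^2\,dt}{|t|(t^2+\rho^2)}=\int_E\frac{dt}{|t|}-\log2.
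\]
Together with \eqref{Flow}, this yields $\int_Edt/|t|\le\log(32\pi^2d^2)\le2\log(18d)$.
\end{proof}

Averaging over Gaussian lines gives a statement in $\R^n$ in which the dimension plays no role.

\begin{corollary}\label{C:remez}
Suppose that $V(x)>0$. For $r>0$ let
\[
A_r=\{z\in\R^n:V(x+\sqrt2\,rz)>V(x)/2\}.
\]
Then
\[
\int_0^\infty\big(1-\gamma(A_r)\big)\frac{dr}r\le\log(18d).
\]
\end{corollary}

\begin{proof}
Apply Proposition \ref{P:remez} to the nonnegative polynomial $Q(t)=V(x+\sqrt2\,tz)/V(x)$, and integrate with respect to $d\gamma(z)$. By the symmetry of $\gamma$, positive and negative values of $t$ contribute equally.
\end{proof}

\subsubsection{Faber--Krahn type estimates}

We next compare the eigenvalue $\lambda(b)$ with the measure of the removed half-line. Equality holds at $b=0$, where the eigenfunction is $f(x)=x$.

\begin{proposition}\label{P:eig}
For every $b\in\R$ one has $\lambda(b)\ge2\Phi(b)$. Moreover, $\lambda(b)\ge3$ for $b\ge3$.
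\end{proposition}

\begin{proof}
Let $f>0$ be the first eigenfunction on $(b,\infty)$. In this proof $\int$ denotes integration over $(b,\infty)$ against $\varphi\,dx$, and $R(f)=(\int f)^2/\int f^2$. Integrating the equation gives $\lambda\int f=f'(b)\varphi(b)$. Hadamard's formula reads $\lambda'(b)=\varphi(b)f'(b)^2/\int f^2$. Therefore
\begin{equation}\label{had}
-\Big(\frac1\lambda\Big)'(b)=\frac{R(f)}{\varphi(b)}.
\end{equation}
In particular $\lambda$ is strictly increasing, $\lambda(0)=1$, and $\lambda'(0)=\sqrt{2/\pi}$.

Suppose first that $b\ge0$. We use the convexity of $\lambda$, which is familiar from the Beckner--Kenig--Pipher proof of the Friedland--Hayman inequality, see \cite[Chapter 12]{CS}. To recall why it holds, let $Z$ be the stationary Ornstein--Uhlenbeck process. The probability that $Z\ge b$ on $[0,T]$ is log-concave in $b$ by Pr\'ekopa's theorem, and its exponential rate of decay in $T$ is $\lambda(b)$. Consequently
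\[
\lambda(b)\ge1+\sqrt{2/\pi}\,b\ge2\Phi(b),\qquad b\ge0.
\]
This also proves the last assertion.

Suppose now that $b=-c<0$, so that $0<\lambda<1$. An integration by parts shows that
\[
x\longmapsto\int_0^\infty\big(1-e^{-xt-t^2/2}\big)t^{-\lambda-1}dt
\]
solves the eigenvalue equation. It has polynomial growth at $+\infty$, while the independent solutions are not square integrable there. Hence $f$ is a positive multiple of this function, and $f'$ is positive and log-convex.

The equation gives $f''(b)=-cf'(b)$, so $e^{cx}f'(x)$ is nondecreasing on $[b,\infty)$. Let $g(x)=1-e^{-c(x+c)}$. Since $f'/g'$ is nondecreasing and $f(b)=g(b)=0$, the quotient $f/g$ is nondecreasing. Normalize $f$ so that $\int f=\int g$. Then $f-g$ is nonpositive to the left of some point $x_0$ and nonnegative to its right, while $f+g$ is increasing. Thus
\[
\int f^2-\int g^2=\int(f-g)\big(f+g-(f+g)(x_0)\big)\ge0,
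\]
that is, $R(f)\le R(g)$.

Put $q=1-e^{-c^2/2}$. Completing the square, we find
\[
\int g=\Phi(c)-\frac12+\frac q2,\qquad \int g^2=q.
\]
We have $(\Phi(c)-\frac12)^2\le q/\pi$, as one sees by differentiating in $c$ and using $\Phi(c)-\frac12\le c/\sqrt{2\pi}$. Since $q\le c^2/2$, it follows that
\[
\sqrt{2R(f)}\le\sqrt{2/\pi}+\sqrt{q/2}\le k(c),\qquad\text{where}\quad k(c)=\sqrt{2/\pi}+c/2.
\]

The function $D(c)=\varphi(c)/k(c)-\Phi(-c)$ vanishes at $0$ and at $+\infty$. Its derivative
\[
D'(c)=\frac{\varphi(c)}{k(c)^2}\Big(\frac2\pi-\frac12-\frac{c^2}4\Big)
\]
is first positive and then negative. Hence $D\ge0$, and we obtain $2R(f)\le\varphi(b)^2/\Phi(b)^2$. By \eqref{had}, this says that $-(1/\lambda)'\le-(1/(2\Phi))'$ on $(-\infty,0)$. Integration from $b$ to $0$ gives $1/\lambda(b)\le1/(2\Phi(b))$.
\end{proof}

We shall need a version of this bound in which the Dirichlet condition is replaced by a large potential.

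\begin{corollary}\label{C:soft}
Let either $0<\beta<1$ and $\alpha=2\beta$, or $\alpha=2+\ve$ and $\beta=\beta(\ve)>1$ be sufficiently close to $1$. There is $\Lambda=\Lambda(\alpha,\beta)$ such that for every Borel set $A\subset\R^n$ and every real $f\in W^{1,2}(\gamma)$
\begin{equation}\label{soft}
\int|\nabla f|^2d\gamma+\Lambda\int_Af^2d\gamma\ge\big(2\beta-\alpha(1-\gamma(A))\big)\int f^2d\gamma.
\end{equation}
\end{corollary}

\begin{proof}
We may assume that $f\ge0$, $\int f^2d\gamma=1$ and $\theta=\gamma(A)>0$. Let $0<\delta<1$ and $\Lambda=3\delta^{-3}$, and denote by $e$ the left-hand side of \eqref{soft}. We claim that
\begin{equation}\label{two}
e\ge2(1-\delta)^3\theta,\qquad\text{and}\qquad e\ge3(1-\delta)^3\theta\quad\text{if }(1-\delta)\theta\ge\Phi(3).
\end{equation}
This is clear if $e\ge3\theta$. Otherwise $\gamma(A\cap\{f>\delta\})\le e/(\Lambda\delta^2)\le\delta\theta$. The function $g=(f-\delta)_+$ then vanishes on a set of measure at least $(1-\delta)\theta$, and $\|g\|_{L^2(\gamma)}\ge1-\delta$. Theorem \ref{T:ehr} and Proposition \ref{P:eig}, applied to $g$, give \eqref{two}.

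In the first case it suffices to choose $(1-\delta)^3=\beta$. In the second case let $\theta_0=(1+\Phi(3))/2$, and take $\delta$ so small that $(1-\delta)\theta_0\ge\Phi(3)$. By \eqref{two},
\[
e+(2+\ve)(1-\theta)\ge
\begin{cases}
2(1-\delta)^3+\ve(1-\theta_0),&\theta\le\theta_0,\\
3(1-\delta)^3\theta_0,&\theta\ge\theta_0.
\end{cases}
\]
If $\delta$ is small in terms of $\ve$, both quantities on the right exceed $2$.
\end{proof}

\subsubsection{The proof of Theorem \ref{T:decay}}

Let $\alpha,\beta,\Lambda$ be as in Corollary \ref{C:soft}, and put $\ell=(\Lambda/V(x))^{1/2}$. Both parts of the theorem follow from the inequality
\begin{equation}\label{master}
e^{-tH}1(x)\le(18d)^\alpha\Big(\frac{\ell^2}t\Big)^\beta.
\end{equation}
This is trivial when $t\le\ell^2$, so we suppose that $\tau_0=\log\ell$ is smaller than $\tau_1=\log\sqrt t$.

The process $Z_\tau=e^{-\tau}W_{e^{2\tau}}$ is a stationary diffusion with law $\gamma$ and generator $\Delta-z\cdot\nabla$. Writing $r=e^\tau$, we set
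\[
U(\tau,z)=\min\big\{\Lambda,\ 2r^2V(x+\sqrt2\,rz)\big\}.
\]
For $r\ge\ell$ we have $U(\tau,\cdot)=\Lambda$ on the set $A_r$ of Corollary \ref{C:remez}. Consider the function
\[
v(\tau,z)=\E\Big[\exp\Big(-\int_\tau^{\tau_1}U(\tau',Z_{\tau'})\,d\tau'\Big)\,\Big|\,Z_\tau=z\Big].
\]
The substitution $\sigma=e^{2\tau}$ in \eqref{FK} shows that
\[
e^{-tH}1(x)\le\int v(\tau_0,z)\,d\gamma(z)\le\|v(\tau_0,\cdot)\|_{L^2(\gamma)}.
\]
Now $v$ solves $\p_\tau v+\Delta v-z\cdot\nabla v=Uv$ with $v(\tau_1,\cdot)=1$, and $U$ is bounded and continuous. The energy identity and \eqref{soft} give
\[
\frac12\frac d{d\tau}\int v^2d\gamma=\int\big(|\nabla v|^2+Uv^2\big)d\gamma\ge\big(2\beta-\alpha(1-\gamma(A_r))\big)\int v^2d\gamma.
\]
Integrating from $\tau_0$ to $\tau_1$, we obtain
\[
\|v(\tau_0,\cdot)\|_{L^2(\gamma)}\le\Big(\frac{\ell^2}t\Big)^\beta\exp\Big(\alpha\int_\ell^{\sqrt t}\big(1-\gamma(A_r)\big)\frac{dr}r\Big).
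\]
Corollary \ref{C:remez} now yields \eqref{master}. \qed

\subsubsection{The end of the proof of Theorem \ref{T:upper}}

The operator $V^{1/2}H^{-1/2}$ is given by the nonnegative kernel of $\pi^{-1/2}V^{1/2}\int_0^\infty t^{-1/2}e^{-tH}dt$. Its norm on $L^\infty$ is therefore found by applying it to $1$. By part (a) of Theorem \ref{T:decay} with $\beta=3/4$, this norm is at most
\[
\pi^{-1/2}\int_0^\infty\min\big\{1,\ C(d^2/\sigma)^{3/4}\big\}\frac{d\sigma}{\sqrt\sigma}\le C'd.
\]
Since the norm on $L^2$ is at most $1$, the Riesz--Thorin theorem gives \eqref{U1}.

Let $S=V\int_0^\infty e^{-tH}dt$, which also has a nonnegative kernel. By part (b),
\[
S1\le\int_0^\infty\min\big\{1,\ C_\ve d^{2+\ve}\sigma^{-\beta}\big\}\,d\sigma\le C'_\ve d^{2+\ve}.
\]
On the other hand, by \eqref{FK},
\[
S^*1(x)=\int_0^\infty e^{-tH}V(x)\,dt=\E\Big[1-\exp\Big(-\int_0^\infty V(x+\sqrt2\,W_\sigma)\,d\sigma\Big)\Big]\le1.
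\]
Interpolation between $L^1$ and $L^\infty$ gives $\|S\|_{p\to p}\le C_\ve d^{2-2/p+\ve}$.

For $f\in C_0^\infty(\R^n)$ we have $\int_0^Te^{-tH}Hf\,dt=f-e^{-TH}f$, which tends pointwise to $f$. Thus $SHf=Vf$. It follows that $S=VH^{-1}$, which proves \eqref{U3}. Passing to the closure, we also see that $\mathrm{Dom}(H)\subset\mathrm{Dom}(\Delta)$ and that $-\Delta H^{-1}=I-S$.

To prove \eqref{U2}, fix $q\in(p,\infty)$ and $\eta>0$. Lemma \ref{L:interp}, with $A=-\Delta$ and $r=q$, gives
\[
\|(-\Delta)^{1/2}H^{-1/2}\|_{q\to q}\le C_{q,\eta}\,d^{1+\eta}.
\]
The same operator is a contraction on $L^2$. By the Riesz--Thorin theorem and \eqref{stein},
\[
\|\nabla H^{-1/2}\|_{p\to p}\le C_{p,q,\eta}\,d^{(1+\eta)\frac{1-2/p}{1-2/q}}.
\]
It remains to take $q$ large and $\eta$ small. \qed

\subsection{The case of groups}

We now prove part (ii) of Theorem \ref{T:groups}. If $n=0$ or $m=0$, the group is abelian and \eqref{stein} applies. We thus assume that $n,m\ge1$, and use the coordinates \eqref{fields} to write
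\[
-L=A_1+A_2,\qquad A_1=-\Delta_x,\qquad A_2=-\sum_jY_j^2.
\]
After a Fourier transform in $y$, the operator $A_2$ becomes multiplication by
\[
V_\xi(x)=\sum_j(b_j(x)\cdot\xi)^2.
\]
This is a nonnegative polynomial in $x$ of degree at most $2s$, and it is nonzero for almost every $(x,\xi)$. For each fixed $x$, the operator $e^{-tA_2}$ is convolution in $y$ with a centered, possibly degenerate, Gaussian measure. Hence $A_1$, $A_2$ and $-L$ are admissible.

We apply \eqref{U3} with $p=2$ to each $-\Delta_x+V_\xi$. The constant does not depend on $\xi$, so Plancherel's theorem gives, for every $\eta>0$,
\[
\|A_1f\|_2+\|A_2f\|_2\le C_\eta\,s^{1+\eta}\|Lf\|_2,\qquad f\in C_0^\infty(\G).
\]
This extends by closure to $\mathrm{Dom}(L)$. Let $p<p_1<4$. Lemma \ref{L:interp}, with $q=2$ and $r=2p_1/(4-p_1)$, shows that the norm of $A_k^{1/2}(-L)^{-1/2}$ on $L^{p_1}$ is at most $C_{p_1,\eta}s^{(1+\eta)/2}$. Its norm on $L^2$ is at most $1$. Its norm on $L^p$ is therefore at most a constant times $s$ to the power
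\[
\frac{1+\eta}2\cdot\frac{1-2/p}{1-2/p_1}.
\]
For $p_1$ close to $4$ and $\eta$ small, this exponent is less than $1-2/p+\ve$.

Finally, we apply \eqref{stein} twice. For fixed $y$ it controls $|\nabla_xf|$ by $A_1^{1/2}f$. For fixed $x$, a linear change of the variable $y$ turns $A_2$ into minus the Laplacian in some of the coordinates, and $\sum|Y_jf|^2$ into the squared length of the corresponding gradient. Hence
\[
\|\sqrt{\Gamma(f)}\|_p\le C_p\big(\|A_1^{1/2}f\|_p+\|A_2^{1/2}f\|_p\big)\le C_{p,\ve}\,s^{1-2/p+\ve}\|(-L)^{1/2}f\|_p.
\]
This completes the proof. \qed

\section{Lower bounds}

In this section we prove Theorem \ref{T:lower} and part (i) of Theorem \ref{T:groups}. The potential will have about $N$ bumps of height comparable to $N^2$ and radius $1/N$. Their total capacity is bounded, while their total volume is comparable to $N^{-2}$. We write $B_r$ for the ball of radius $r$ about the origin of $\R^3$.

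\begin{proposition}\label{P:ex}
For every sufficiently large integer $N$ there exist a real polynomial $P$ on $\R^3$, of degree at most $N$, and a function $u\in C_0^\infty(B_3)$, such that
\[
|u|+|-\Delta u+P^2u|\le C
\]
and, for $1\le p\le\infty$,
\[
\|Pu\|_p\ge cN^{1-2/p},\qquad\|\nabla u\|_p\ge cN^{1-2/p},\qquad\|P^2u\|_p\ge cN^{2-2/p}.
\]
\end{proposition}

\begin{proof}
Fix a Schwartz function $\psi\ge0$ such that $\psi\ge1$ on $B_1$ and $\hat\psi$ is supported in $B_{1/20}$. Let $\mathcal Z=N^{-1/3}\mathbb Z^3\cap B_{1/2}$, a set whose cardinality is comparable to $N$, and put
\[
\Psi(x)=\sum_{z\in\mathcal Z}\psi(N(x-z)).
\]
Since the points $Nz$ are $1$-separated, $\Psi\le C$. The spectrum of $\Psi$ lies in $B_{N/20}$. By Bernstein's inequality, its directional derivatives of order $k$ are bounded by $C(N/20)^k$.

Let $0<\kappa\le1$ be a constant to be chosen, and let $P$ be the Taylor polynomial of degree $N$ of $\kappa N\Psi$ at the origin. On $B_4$ we have, for large $N$,
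\[
|P-\kappa N\Psi|\le C\kappa N\frac{(N/5)^{N+1}}{(N+1)!}\le C\kappa N(e/5)^{N+1}\le\kappa.
\]
Consequently $V=P^2$ has the following three properties:
\begin{itemize}
\item[(i)] $V\le C\kappa^2(1+N^2\Psi)$ on $B_4$;
\item[(ii)] $V\le C$ on $B_4\setminus B_1$, by the rapid decay of $\psi$;
\item[(iii)] $V\ge\kappa^2N^2/4$ on $\Omega=\bigcup_{z\in\mathcal Z}B(z,1/N)$.
\end{itemize}
The balls that form $\Omega$ are disjoint, and $|\Omega|\ge cN^{-2}$.

The Newtonian potential of $N^2\psi(N(\cdot-z))$ at $x$ is at most $C/(1+N|x-z|)$. Boundedly many points of $\mathcal Z$ lie within distance $2N^{-1/3}$ of $x$. Over the others, comparison with an integral gives $\sum|x-z|^{-1}\le CN$. From (i) we infer that
\[
\sup_x\int_{B_4}\frac{V(y)}{4\pi|x-y|}\,dy\le C\kappa^2.
\]
We fix $\kappa$ so that the right-hand side is at most $\frac12$. By the contraction principle, the equation
\[
w(x)=1-\int_{B_4}\frac{V(y)w(y)}{4\pi|x-y|}\,dy
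\]
has a solution with $\frac12\le w\le1$. It is smooth in $B_4$ and satisfies $\Delta w=Vw$ there. By (ii) and interior estimates, $|\nabla w|\le C$ on $B_3\setminus B_2$.

Let $u=\chi w$, where $\chi\in C_0^\infty(B_3)$ is a fixed function equal to $1$ on $B_2$. Then
\[
-\Delta u+Vu=-2\nabla\chi\cdot\nabla w-w\Delta\chi
\]
is bounded by an absolute constant. The lower bounds for $Pu$ and $P^2u$ follow from (iii).

For the gradient, we test $\Delta w=Vw$ against a cut-off function supported in $B(z,1/N)$, equal to $1$ on the concentric ball of half the radius, and with gradient at most $CN$. This gives
\[
cN^{-1}\le N\int_{B(z,1/N)}|\nabla w|.
\]
Thus the mean of $|\nabla u|$ over $\Omega$ is at least $cN$, and H\"older's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:lower}]
Take $N=\lfloor d/2\rfloor$ and $V=P^2$, and suppose first that $n=3$. By Proposition \ref{P:ex} and \eqref{moment}, both $\|Hu\|_p$ and $\|H^{1/2}u\|_p$ are bounded by an absolute constant. It suffices to apply $V^{1/2}H^{-1/2}$ and $\nabla H^{-1/2}$ to $H^{1/2}u$, and $VH^{-1}$ to $Hu$.

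If $n>3$, we regard $V$ as a function of the first three variables, and replace $u$ by $u(x)\zeta(x'/R)$, with $0\ne\zeta\in C_0^\infty(\R^{n-3})$. Letting $R\to\infty$, we obtain the same bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:groups} \emph{(i)}]
Let $\mathfrak n$ be the abelian Lie algebra with basis $e_\nu$, where $\nu\in\mathbb N^3$ and $|\nu|\le s-1$. We adjoin commuting elements $X_1,X_2,X_3$. The bracket $[X_i,e_\nu]$ is obtained by raising the $i$-th index of $\nu$ by one, and is zero if $|\nu|=s-1$. The resulting Lie algebra is stratified of step $s$, with first layer spanned by $X_1,X_2,X_3$ and $Y=e_0$. The corresponding group $\G_s$ is of Grushin type, and \eqref{fields} becomes
\[
X_i=\p_{x_i},\qquad Y=\sum_{|\nu|\le s-1}\frac{x^\nu}{\nu!}\,\p_{y_\nu}.
\]

Let $P$ and $u$ be given by Proposition \ref{P:ex} with $N=s-1$. With $\xi_\nu=\p^\nu P(0)$ we have $Ye^{i\xi\cdot y}=iP(x)e^{i\xi\cdot y}$. Choose $\zeta\in C_0^\infty(\mathfrak n)$ with $\|\zeta\|_p=1$, and set
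\[
f_R(x,y)=R^{-\dim\mathfrak n/p}\,u(x)\,e^{i\xi\cdot y}\,\zeta(y/R).
\]
Every term in which a derivative falls on $\zeta$ carries a factor $R^{-1}$. Hence, as $R\to\infty$,
\[
\|f_R\|_p=\|u\|_p,\qquad\|Yf_R\|_p\to\|Pu\|_p,\qquad\|Lf_R\|_p\to\|-\Delta u+P^2u\|_p.
\]
By \eqref{RG} and \eqref{moment},
\[
\|Yf_R\|_p\le C\,\mathcal R_p(\G_s)\|f_R\|_p^{1/2}\|Lf_R\|_p^{1/2}.
\]
Passing to the limit and using Proposition \ref{P:ex}, we conclude that $\mathcal R_p(\G_s)\ge c\,s^{1-2/p}$.
\end{proof}

\end{document}
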